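\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmrk}[theorem]{Remark}
\newenvironment{remark}{\begin{rmrk}\em}{\end{rmrk}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\leb}{\mathfrak{m}}
\newcommand{\hol}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\proof}{\noindent\textsc{Proof.} }
\newcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}

\begin{document}

\title{\textbf{Gaussian bounds and diffusion limits for arbitrary planar Lorentz gases with finite horizon}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a planar Lorentz gas with an arbitrary array of dispersing scatterers, subject only to uniform bounds on their shape, their separation and the free path. No periodicity, randomness or recurrence is assumed. We prove that the probability of going from one scatterer to another in $n$ collisions satisfies two-sided Gaussian bounds, is H\"older continuous on the diffusive scale, and gives the correlations of local observables to leading order. In particular, every such gas is Krickeberg mixing, with a rate of exact order $1/n$. We then describe its scaling limits. Every sequence of scales has a subsequence along which the particle converges, with a local limit theorem, to a uniformly elliptic diffusion in divergence form. As an application, uniformly global observables are characterized as those for which global-local mixing holds uniformly in space. The main tool is an estimate that bounds the oscillation of an evolved observable over standard pairs by the local dissipation of its $L^2$ norm.

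\bigskip\noindent
\textbf{Mathematics Subject Classification (2020):} 37A40, 37C83, 37A25, 35K08, 60F17.

\bigskip\noindent
\textbf{Keywords:} aperiodic Lorentz gas, Gaussian bounds, local limit theorem, infinite ergodic theory, Krickeberg mixing, global observables.
\end{abstract}

\section{Introduction}

A dynamical system $(\M,\mu,T)$ with an infinite invariant measure carries two kinds of observables, and each leads to a notion of mixing. \emph{Local} observables are integrable functions. The system is \emph{Krickeberg mixing} \cite{kr} if there is a sequence $a_n$ such that
\begin{equation}\label{km}
\lim_{n\to\infty}a_n^{-1}\,\mu((h\circ T^n)g)=\mu(g)\,\mu(h)
\end{equation}
for all sufficiently regular $g,h$ with bounded support. \emph{Global} observables are bounded functions $F$ whose averages over large sets tend to a number $\overline\mu(F)$. They are \emph{uniformly global} if the convergence is uniform in the position of the sets. \emph{Global-local mixing} \cite{l10} means that
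\begin{equation}\label{glm}
\lim_{n\to\infty}\mu((F\circ T^n)g)=\overline\mu(F)\,\mu(g),\qquad g\in L^1(\mu).
\end{equation}

For expanding maps with an indifferent fixed point, (\ref{glm}) was proved in \cite{bgl,bl} under structural conditions on the branches. Canestrari and Lenci \cite{cl24} treated general full-branched maps by restricting to uniformly global observables. Coates and Melbourne \cite{com} then obtained all global observables for a wide family of intermittent maps.

The definitions, however, were made with extended mechanical systems in mind. The basic example is the Lorentz gas, in which a point particle bounces off an infinite array of convex scatterers. If the array is periodic and the horizon is finite, the particle converges to a Brownian motion \cite{bs} and satisfies a local limit theorem \cite{sv}, from which (\ref{km}) and (\ref{glm}) follow \cite{dn}. The proofs pass to a compact quotient. They have been adapted to local perturbations of a periodic array \cite{dsv} and to some asymptotically periodic systems \cite{dn}.

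A general array has no compact quotient, and the available results are qualitative. Lenci \cite{l03} proved that a recurrent gas is ergodic. Canestrari and Lenci \cite{cl26} proved that it is K-mixing, which gives (\ref{glm}) when $\mu(g)=0$. The recent survey \cite{dl} records no diffusion theorem beyond local perturbations of a periodic array. We know of no earlier Gaussian bound, upper or lower, for a general gas.

Here we show that diffusion needs no order in the array, whether periodic or statistical. For \emph{every} gas with uniform geometry and finite horizon, the transition probabilities obey the estimates that Nash \cite{na} and Aronson \cite{ar} found for uniformly parabolic equations, and Delmotte \cite{de} for reversible random walks (Theorem \ref{thm-gauss}). This gives (\ref{km}) with $a_n\asymp1/n$. Moreover, every scaling limit of the gas is governed by an equation
\[
\rho\,\partial_tu=\operatorname{div}(\mathbf A\nabla u),
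\]
with $\mathbf A$ symmetric and uniformly elliptic (Theorem \ref{thm-limit}). This is the counterpart, for a deterministic dynamics, of the compactness theorems of Spagnolo \cite{sp} and of Stroock and Zheng \cite{sz}. It also identifies the dynamical meaning of the uniformly global observables of \cite{cl24} (Corollary \ref{cor-global}).

The proof starts from the average $u_n$ of $h\circ T^n$ along unstable manifolds. The $L^2$ norm of $u_n$ decreases with $n$, and the loss at each step is the square norm of a martingale increment. We use this loss as a Dirichlet energy, in the spirit of \cite{kv}. The central step, Proposition \ref{prop-main}, says that the energy dissipated near a scatterer controls the oscillation of $h\circ T^n$ over all standard pairs there. It rests on a uniform version of Sinai's local ergodicity theorem \cite{si}, which we derive from De Giorgi's theorem on sets of finite perimeter. Short curves are weighted much as in \cite{dz}. The remaining tools come from parabolic equations: Nash's inequality \cite{na}, exponential weights \cite{da}, chaining \cite{fs} and hole filling \cite{wi}. The idea that energy estimates alone give heat kernel bounds in two dimensions is from \cite{amt}.

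\medskip
Section \ref{sec-setup} defines the gases, states the two theorems and derives their corollaries. Section \ref{sec-proofs} recalls the standard facts on dispersing billiards that we use, and proves the theorems.

\section{Setup}\label{sec-setup}

\subsection{Lorentz gases}

Let $\{O_i\}_{i\in I}$ be compact convex subsets of $\R^2$, the \emph{scatterers}. We assume that, for some positive constants $\kappa_\pm,\tau_\pm$:
\begin{itemize}
\item[(A1)] Each $\partial O_i$ is a $C^3$ curve whose curvature satisfies $\kappa_-\le\kappa\le\kappa_+$ and $|\kappa'|\le\kappa_+$.
\item[(A2)] $\operatorname{dist}(O_i,O_j)\ge\tau_-$ for $i\ne j$.
\item[(A3)] Every segment of length $\tau_+$ meets a scatterer.
\end{itemize}
The \emph{cell} $\M_i=\partial O_i\times[-\pi/2,\pi/2]$ is the set of outgoing unit vectors on $\partial O_i$, with the usual coordinates $(r,\ph)$. The billiard map $T$ acts on $\M=\bigsqcup_i\M_i$ and preserves the infinite measure $d\mu=\cos\ph\,dr\,d\ph$. The involution $\mathcal I(r,\ph)=(r,-\ph)$ preserves $\mu$ and each cell, and $\mathcal IT\mathcal I=T^{-1}$.

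Let $z_i$ be the centroid of $O_i$, and put $Z(x)=z_i$ for $x\in\M_i$. With $\mu_i=\mu(\M_i)$, the \emph{transition kernel} is
\[
p_n(i,j):=\frac{\mu(\M_i\cap T^{-n}\M_j)}{\mu_i\,\mu_j}.
\]
We have $\sum_j\mu_jp_n(i,j)=1$ and, by time reversal, $p_n(i,j)=p_n(j,i)$. The sequence of scatterers hit by the particle is not a Markov chain, and $p_n$ is not a semigroup.

\paragraph*{Convention.} The positive constants $C,c$ may change from line to line. They depend only on $\kappa_\pm,\tau_\pm$ and on any parameters shown as subscripts. For a function $g$ on a cell, $\|g\|$ is the sum of its supremum norm and its Lipschitz constant.

\subsection{Gaussian bounds}

\begin{theorem}\label{thm-gauss}
There are $C,c,\gamma>0$, depending only on $\kappa_\pm,\tau_\pm$, such that every gas satisfying (A1)--(A3) has the following properties, for all $n\ge1$.
\begin{itemize}
\item[(a)] For all $i,j$,
\[
p_n(i,j)\le\frac Cn\,e^{-c|z_i-z_j|^2/n}.
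\]
If $n\ge C$ and $|z_i-z_j|\le cn$, then also
\[
p_n(i,j)\ge\frac cn\,e^{-C|z_i-z_j|^2/n}.
\]
\item[(b)] For all $i,j,i',j'$ and $m\ge n$,
\[
|p_n(i,j)-p_m(i',j')|\le\frac Cn\left(\frac{|z_i-z_{i'}|+|z_j-z_{j'}|+\sqrt{m-n}}{\sqrt n}\right)^{\gamma}.
\]
\item[(c)] If $g$ and $h$ are Lipschitz functions supported on $\M_i$ and $\M_j$ respectively,
\[
|\mu((h\circ T^n)g)-p_n(i,j)\,\mu(g)\,\mu(h)|\le C\,n^{-1-\gamma}\,\|g\|\,\|h\|.
\]
\end{itemize}
\end{theorem}

Some restriction on $|z_i-z_j|$ is needed in the lower bound, since the particle has finite speed. By (a), the mean square displacement from any cell is comparable to $n$ for large $n$.

\begin{corollary}
Fix a scatterer $o\in I$ and set $a_n=p_n(o,o)$. Then $c/n\le a_n\le C/n$ for large $n$. For Lipschitz $g,h$ supported on finitely many cells,
\[
\mu((h\circ T^n)g)=a_n\,\mu(g)\,\mu(h)+O(n^{-1-\gamma/2}).
\]
In particular, every gas satisfying (A1)--(A3) is Krickeberg mixing.
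\end{corollary}

\proof Split $g,h$ over the cells, apply (c), and use (b) to replace each $p_n(i,j)$ with $a_n$. The bounds on $a_n$ come from (a).
\qed

\subsection{Scaling limits}

\begin{theorem}\label{thm-limit}
Consider a gas satisfying (A1)--(A3) and a sequence $R_k\to\infty$. There exist a subsequence, a measurable function $\rho$ and a measurable field $\mathbf A$ of symmetric matrices on $\R^2$, with $c\le\rho\le C$ and $c\le\mathbf A\le C$, for which the following statements hold. Let $q(t,z,z')$ be the continuous heat kernel of
\[
\mathcal L=\rho^{-1}\operatorname{div}(\mathbf A\nabla\,\cdot\,)
\]
with respect to $\rho\,dz$. Then, along the subsequence:
\begin{itemize}
\item[(a)] $R_k^{-2}\sum_i\mu_i\,\delta_{z_i/R_k}\to\rho\,dz$ vaguely.
\item[(b)] $R_k^2\,p_n(i,j)-q(n/R_k^2,\,z_i/R_k,\,z_j/R_k)\to0$, uniformly when the arguments of $q$ stay in a compact subset of $(0,\infty)\times\R^2\times\R^2$.
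\item[(c)] Let $x$ have any distribution absolutely continuous with respect to $\mu$. The process $t\mapsto R_k^{-1}Z(T^{tR_k^2}x)$, interpolated linearly between collisions, converges in law in $C([0,\infty),\R^2)$ to the diffusion generated by $\mathcal L$ and started at $0$.
\end{itemize}
Statements (a) and (b) also hold if the gas varies with $k$, with fixed $\kappa_\pm,\tau_\pm$.
\end{theorem}

\begin{remark}
Subsequences cannot be avoided. Take a periodic gas and a sequence of radii whose consecutive ratios tend to infinity. In every other annulus so defined, add a small disc to each period cell. Along suitable scales, $\rho$ equals either of two different constants, and the two kernels differ because $\int q\rho\,dz'=1$. Note also that time is counted in collisions throughout the paper.
\end{remark}

\subsection{Global observables}

Let $F:\M\to\R$ be bounded and uniformly continuous, with the same modulus on all cells. For a square $Q\subset\R^2$, let $\langle F\rangle_Q$ be the $\mu$-average of $F$ over $\{Z\in Q\}$.

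We call $F$ \emph{uniformly global}, with average $b$, if $\langle F\rangle_Q\to b$ uniformly as the side of $Q$ tends to infinity. We call it \emph{global at the origin}, with average $b$, if $\langle F\rangle_{RQ}\to b$ as $R\to\infty$ for every square $Q$. These are the classes $\mathbb G_U\subset\mathbb G_O$ of \cite{dn}. Set
\[
F_n(i):=\frac1{\mu_i}\int_{\M_i}F\circ T^n\,d\mu .
\]

\begin{corollary}\label{cor-global}
For a gas satisfying (A1)--(A3):
\begin{itemize}
\item[(a)] $F$ is uniformly global with average $b$ if and only if $\sup_i|F_n(i)-b|\to0$.
\item[(b)] $F$ is global at the origin with average $b$ if and only if $\sup_{|z_i|\le K\sqrt n}|F_n(i)-b|\to0$ for every $K$. In this case (\ref{glm}) holds with $\overline\mu(F)=b$.
\end{itemize}
\end{corollary}

\proof We may assume $b=0$. Approximate $F$ uniformly by functions that are uniformly Lipschitz on the cells. Sum Theorem \ref{thm-gauss}(c) over $|z_j-z_i|\le K\sqrt n$, bound the remaining terms by Theorem \ref{thm-gauss}(a), and let $K\to\infty$. For $g$ supported on $\M_i$ with $\|g\|\le1$, this gives, uniformly in $i$ and $g$,
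\begin{equation}\label{Fsum}
\mu((F\circ T^n)g)=\mu(g)\sum_jp_n(i,j)\,\mu(F1_{\M_j})+o(1).
\end{equation}

Take scales $R_k\to\infty$ and centers $y_k\in\R^2$, with $y_k=0$ in case (b). Apply Theorem \ref{thm-limit} to the gas translated by $-y_k$. Along a further subsequence,
\[
R_k^{-2}\sum_j\mu(F1_{\M_j})\,\delta_{(z_j-y_k)/R_k}\to\Phi\rho\,dz
\]
for some $\Phi\in L^\infty$. The condition on the averages of $F$ says that all such limits $\Phi$ vanish. By (\ref{Fsum}) and Theorem \ref{thm-limit}(b), the condition on $F_n$ says that $e^{t\mathcal L}\Phi=0$ for all such limits and all $t>0$. The two are equivalent, because $e^{t\mathcal L}\Phi\to\Phi$ weakly as $t\to0$.

Finally, (\ref{glm}) follows from (\ref{Fsum}) and the density of Lipschitz functions in $L^1$.
\qed

\section{Proofs}\label{sec-proofs}

\subsection{Standard facts}

Cut each cell into homogeneity strips along the lines $\ph=\pm(\pi/2-k^{-2})$, $k\ge k_0$. Let $\mathbb S$ be the union of these lines and let $\mathcal S_0=\partial\M$. A curve is \emph{homogeneous} if it lies in one strip. An \emph{unstable curve} is a graph with
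\[
\kappa_-\le d\ph/dr\le\kappa_++1/\tau_-,\qquad|d^2\ph/dr^2|\le b_1+b_2\cos^2\ph .
\]
\emph{Stable curves} are the images of unstable curves under $\mathcal I$. On such curves we measure the length $|\cdot|$ by $d\ph$, which is comparable to arc length.

A \emph{standard pair} $\ell$ is a probability measure $\varrho\,d\ph$ on a homogeneous unstable curve $V$, where $\log\varrho$ is $\frac13$-H\"older in $\ph$ with constant $b_3$. This class is invariant under translations in $r$.

The unstable manifold $W^u(x)$ is the maximal curve through $x$ whose images under $T^{-n}$, $n\ge0$, are homogeneous unstable curves. The stable manifold $W^s(x)$ is defined in the same way for forward images, except that we require homogeneity only for $n\ge1$. It may therefore cross $\mathbb S$. We denote by $r^u(x)$ and $r^s(x)$ the distances from $x$ to the nearer endpoint of these manifolds, and by $\leb$ the area $dr\,d\ph$.

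For suitable $k_0,b_1,b_2,b_3$ there are $\Lambda>1$ and $\theta\in[\Lambda^{-1/4},1)$ with the following properties.

\begin{itemize}
\item[(B1)] \emph{Hyperbolicity.} $T$ expands unstable curves and contracts stable curves by a factor at least $\Lambda$. Let $V_k(x)$ be the homogeneous component of $T^kV$ containing $T^kx$. The measure $T^k_*\ell$, conditioned on $V_k(x)$, is a standard pair $\ell_k(x)$. The conditional measures $\mu_W$ of $\mu$ on unstable manifolds are standard pairs, and for them $V_k(x)=W^u(T^kx)$.

\item[(B2)] \emph{Growth lemma.} $\ell(1/|V_k|)\le C(1+\theta^k/|V|)$.

\item[(B3)] \emph{Size of manifolds.} $\ell(r^s<\eps)\le C\eps/|V|$, and $\int_{\M_i}|W^u|^{-1}d\mu\le C$. Let $J$ be a short straight segment in a cell.
\begin{itemize}
\item If $dr\,d\ph\ge0$ on $J$, the set $J\cap\{r^s<\eps\}$ has arc length at most $C\eps$.
\item If $dr\,d\ph<0$ on $J$, the same holds for $r^u$.
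\end{itemize}
In these two statements $C$ may also depend on a lower bound for $\operatorname{dist}(J,\mathcal S_0)$ and, in the second, on the slope.

\item[(B4)] \emph{Holonomy.} Let $\ell,\ell'$ be standard pairs in one cell. Let $\hol:\Gamma\to\Gamma'$ be the holonomy along stable manifolds, where $\Gamma\subset V$ and $\Gamma'\subset V'$ are its full domain and range. It is absolutely continuous. The logarithm of its Jacobian at $x$ is at most $C(|x-\hol x|^{1/3}+\alpha)$ in modulus, where $\alpha$ is the angle between the tangents at $x$ and $\hol x$. On $\Gamma'$, the density $\phi'=d\hol_*(1_\Gamma\ell)/d\ell'$ is comparable to $|V'|/|V|$. The oscillation of $\log\phi'$ on each set $\Gamma'\cap T^{-k}V_k'$ is at most $C\theta^k$.

\item[(B5)] \emph{Disintegration.} If $V$ is an unstable curve and $A\subset\bigcup_{x\in V}W^s(x)$, then
\[
\leb(A)\asymp\int_V|A\cap W^s(x)|\,d\ph(x).
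\]
In particular, the conditional measures $\leb^s_x$ of $\leb$ on stable manifolds are uniformly comparable to normalized length. The same holds with stable and unstable exchanged.

\item[(B6)] \emph{Continuation of singularities.} Consider a small quadrilateral with two unstable and two stable sides. If both unstable sides and one stable side avoid
\[
\textstyle\bigcup_{0\le j<n}T^j\mathbb S\ \cup\ \bigcup_{0\le j\le n}T^j\mathcal S_0,
\]
then so does the whole quadrilateral.
\end{itemize}
Holonomies are taken between given lifts of the two curves to the universal cover of the cell. Only boundedly many lifts are within reach of a given one, and sums over them are understood.

These facts are in Chapters 4, 5 and 7 of \cite{cm}. See Lemma 5.27 for distortion, Theorem 5.52 for (B2), Theorems 5.17 and 5.66 for (B3), Theorem 5.42 and Proposition 5.48 for (B4), and Proposition 4.47 for (B6). Their proofs are local, and the constants depend only on the bounds in (A1)--(A3); compare \cite{l03,dz}. Fact (B5) follows from (B4) by foliating the cell with parallel unstable segments. Fact (B6) holds because the singular set in question consists of nondecreasing curves that can be continued monotonically without ending inside the cell.

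Our conventions differ slightly from those of \cite{cm}, and the differences involve one iterate only. Write $s=d\ph/dr$ and $Y=\tau(s+\kappa)+\cos\ph$, where $\tau$ is the free path, and mark the image point with the subscript 1. Then
\begin{equation}\label{onestep}
\Big|\frac{dr_1}{dr}\Big|=\frac Y{\cos\ph_1},\qquad s_1=\kappa_1+\frac{(s+\kappa)\cos\ph_1}Y .
\end{equation}
Hence $|d\ph_1/d\ph|\ge1+\kappa_-\tau_-$ and $|ds_1/dr_1|\le C+Y^{-3}\cos\ph\cos^2\ph_1\,|ds/dr|$. This gives the invariance of our class of pairs. The expansion in (\ref{onestep}) is comparable to $1/\cos\ph_1$ whatever the value of $\ph$, so homogeneity at time 0 is not needed in (B4).

It remains to justify (B3) for segments. By (\ref{onestep}), $T$ maps a nondecreasing segment onto boundedly many curves of bounded curvature with unstable slopes. The image of arc length has density $O(k^{-2})$ in the $k$th strip. If $r^s(x)<\eps$, then either the homogeneous stable manifold of $Tx$ ends within $C\eps$ of $Tx$, or $x$ is within $C\eps$ of $\mathcal S_0\cup T^{-1}\mathcal S_0$. The first event has length $O(\eps)$, by \cite[Thm.~5.66]{cm} summed over the strips. So does the second, because $T^{-1}\mathcal S_0$ lies on boundedly many curves transversal to $J$. Time reversal gives the statement for $r^u$, since a decreasing segment crosses $\mathbb S$ transversally and finitely often.

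\paragraph{Martingale notation:} We call the sets $T^{-k}V_k$ the \emph{elements of level $k$}. Let $E_k$ be the conditional expectation on them, with respect to $\ell$, and let $\Delta_k=E_{k+1}-E_k$. When no pair is specified, these operators act on each unstable manifold, so they are conditional expectations for $\mu$. Elements of level $k$ have length at most $\pi\Lambda^{-k}$. Orthogonality of martingale increments therefore gives
\begin{align}
|\ell(\phi f)-\ell(\phi)\ell(f)|&\le\sum_{k\ge0}\|\phi-E_k\phi\|_{L^2(\ell)}\,\|\Delta_kf\|_{L^2(\ell)},\label{mart}\\
|\mu(gf)-\mu(gE_0f)|&\le\sum_{k\ge0}\|g-E_kg\|_{L^2(\M_i)}\,\|\Delta_kf\|_{L^2(\M_i)},\label{mart2}
\end{align}
the latter for $g$ supported on $\M_i$.

\paragraph{The graph of scatterers:} Write $i\sim j$ if $|z_i-z_j|\le D$. The constant $D$ is so large that consecutive collisions involve adjacent scatterers, and that every point of the plane is within $D/4$ of a centroid. The graph has bounded degree, and its distance $d(i,j)$ is comparable to $|z_i-z_j|$.

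Functions $a$ on $I$ are identified with functions on $\M$ that are constant on cells. We set $|\nabla a|(i)=\max_{j\sim i}|a(i)-a(j)|$, and we write $\bar v(i)$ for the $\mu$-average of $v$ on $\M_i$.

Take a uniformly Lipschitz partition of unity $\psi_i$ on $\R^2$, with $\psi_i$ supported within $D/2$ of $z_i$ and equal to 1 within distance $c$ of $z_i$. Passing from $a$ to $\sum_ia(i)\psi_i$ transfers the planar inequalities of Nash, Poincar\'e and Morrey to the graph.

\subsection{A Poincar\'e inequality in each cell}

The first lemma compares the averages of a function over two curves joined by stable manifolds.

\begin{lemma}\label{lem-hol}
Let $\ell,\ell'$ be standard pairs on disjoint curves of length at least $\delta$ in one cell. With the notation of (B4), put
\[
\zeta=\|1_\Gamma-1\|_{L^2(\ell)}+\|\phi'-1\|_{L^2(\ell')}.
\]
If $f$ is bounded and constant on stable manifolds, then
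\[
\ell(\Gamma)\,|\ell(f)-\ell'(f)|\le C_\delta\sum_{k\ge0}\min\{\theta^k,\zeta\}\left(\|\Delta_kf\|_{L^2(\ell)}+\|\Delta_kf\|_{L^2(\ell')}\right).
\]
\end{lemma}

\proof We have $\ell(1_\Gamma f)=\ell'(\phi'f)$ and $\ell(\Gamma)=\ell'(\phi')$. By (\ref{mart}), it suffices to show that $1_\Gamma$ and $\phi'$ are within $C_\delta\theta^k$ of their $E_k$-projections in $L^2$. The bound by $\zeta$ is immediate.

Choose $x$ according to $\ell$. Choose $y$ according to $\ell$ conditioned on the element of level $2n$ that contains $x$. Suppose that $x\in\Gamma$. Then $T^nx$, $T^ny$ and $T^n\hol x$ lie within $C\Lambda^{-n}$ of each other. For a large constant $K$, assume that
\begin{itemize}
\item[(i)] $T^n\hol x$ is at distance at least $K\Lambda^{-n}$ from the endpoints of $V_n'(\hol x)$;
\item[(ii)] $r^s(T^ny)\ge K\Lambda^{-n}$.
\end{itemize}
By transversality, $W^s(T^ny)$ meets $V_n'(\hol x)$. This closes a small quadrilateral whose other sides lie on $V_n(x)$, $V_n'(\hol x)$ and $T^nW^s(x)$. By (B6), the new side pulls back under $T^{-n}$ to an arc of $W^s(y)$ that ends on $V'$. Hence $y\in\Gamma$.

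By (B2)--(B4), each of (i) and (ii) fails with probability at most $C_\delta\Lambda^{-n}$. So the event $\{x\in\Gamma,\ y\notin\Gamma\}$ has probability at most $C_\delta\Lambda^{-n}$, which gives
\[
\|1_\Gamma-E_k1_\Gamma\|_{L^2(\ell)}\le C_\delta\Lambda^{-k/4}.
\]
By symmetry the same holds for $1_{\Gamma'}$. The bounds in (B4) then give the estimate for $\phi'$.
\qed

Next we prove local ergodicity in a form that is uniform over all cells of all gases.

\begin{lemma}\label{lem-hopf}
For every $\beta>0$ there is $\eta>0$ with the following property. Let $A\subset\M_i$ be a union of unstable manifolds and $B\subset\M_i$ a union of stable manifolds. If $\leb(A\triangle B)\le\eta$, then $\min\{\leb(A),\leb(\M_i\setminus A)\}\le\beta$.
\end{lemma}

\proof Otherwise there are counterexamples $A_n,B_n$, possibly in different gases, with $\leb(A_n\triangle B_n)\to0$. Passing to a subsequence, we may assume that the perimeters of the scatterers converge. The coordinate rectangles of the cells then converge to an open rectangle $\mathcal R$.

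Fix a compact set $\mathcal K\subset\mathcal R$ and a small $t>0$. Consider pairs $x,y\in\mathcal K$ with $|x-y|\le t$. By (B3), those that violate $r^s(x),r^u(y)\ge Kt$ have measure at most $C_{\mathcal K}t^3$, where $K$ is a large constant. For the others, $W^s(x)$ and $W^u(y)$ meet at a point $[x,y]$.

If $1_{A_n}(x)\ne1_{A_n}(y)$, then $x$ or $[x,y]$ belongs to $A_n\triangle B_n$. By (B5), applied first in $y$ and then in $x$, such pairs have measure at most $C\,\leb(A_n\triangle B_n)$. Thus
\[
\limsup_{n\to\infty}\iint_{x,y\in\mathcal K,\ |x-y|\le t}|1_{A_n}(x)-1_{A_n}(y)|\,dx\,dy\le C_{\mathcal K}\,t^3 .
\]
Mollify $1_{A_n}$ at scale $t$. For large $n$, the result is locally within $O(t)$ of $1_{A_n}$ in $L^1$, and its gradient is locally bounded in $L^1$, uniformly in $t$. Hence a subsequence of $1_{A_n}$ converges in $L^1_{\rm loc}$ to the indicator of a set $A$ of locally finite perimeter. The functions $1_{B_n}$ have the same limit.

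Both $A$ and $\mathcal R\setminus A$ have area at least $\beta$, so the reduced boundary of $A$ contains a point $x_0$. By De Giorgi's theorem \cite[Thm.~3.59]{afp}, the blow-ups of $A$ at $x_0$ converge in $L^1_{\rm loc}$ to a half-plane. Choose orthonormal coordinates $(\xi_1,\xi_2)$, centered at $x_0$, in which this half-plane is $\{\xi_2>0\}$.

Suppose first that $dr\,d\ph\ge0$ on the line $\{\xi_2=0\}$. Put
\[
P^\pm=\{|\xi_1|<Mt,\ 0<\pm\xi_2<t\}.
\]
Given $M$, we can choose $t$ small and then $n$ large so that
\begin{equation}\label{blow}
\leb(P^+\setminus B_n)+\leb(P^-\cap B_n)\le t^2 .
\end{equation}
Let $P$ be the set of points of $P^+\cap B_n$ with $|\xi_1|<(M-CK)t$ and $r^s\ge Kt$. Applying (B3) to the segments parallel to $\{\xi_2=0\}$ gives $\leb(P)\ge(2M-C')t^2$, with $C'$ independent of $M$.

Stable curves are uniformly transversal to these segments. So the stable manifold of a point of $P$, which lies in $B_n$, meets $P^-$ in length at least $ct$ and $P^+$ in length at most $Ct$. By (B5), $\leb(P^-\cap B_n)\ge c\,\leb(P)$. This contradicts (\ref{blow}) when $M$ is large.

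If $dr\,d\ph<0$ on the line, the same argument applies to $A_n$ and unstable manifolds.
\qed

Combining the two lemmas gives the Poincar\'e inequality.

\begin{lemma}\label{lem-poinc}
Let $f$ be bounded and constant on stable manifolds, and let $u=E_0f$. For all $\eps>0$ and $i\in I$,
\[
\|u-\bar u\|_{L^1(\M_i)}\le\eps\,\|u-\bar u\|_{L^2(\M_i)}+C_\eps\sum_{k\ge0}\theta^k\|\Delta_kf\|_{L^2(\M_i)} .
\]
\end{lemma}

\proof Fix a small $\beta>0$ and take $\eta$ from Lemma \ref{lem-hopf}. By (B3) there is $\delta$ such that the set
\[
G=\{x\in\M_i:|W^u(x)|,|W^s(x)|\ge\delta\}
\]
satisfies $\leb(\M_i\setminus G)\le\eta/4$. On $G$ we have $\leb\le C_\delta\,\mu$. Consider the measure $d\nu=\leb(dx)\,\leb^s_x(dy)$, both of whose marginals are $\leb$, and set
\[
\mathcal D=\int_{G\times G}|u(x)-u(y)|\,d\nu .
\]

We first bound $\mathcal D$ from above. Disintegrate the variable $x$ along unstable manifolds $W$ and apply (B5) to each $W$. Then disintegrate $y$ along unstable manifolds $W'$. With $\hat\mu$ the quotient measure, this gives
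\[
\mathcal D\le C_\delta\iint_{|W|,|W'|\ge\delta}\mu_{W'}(\Gamma')\,|\mu_W(f)-\mu_{W'}(f)|\,d\hat\mu(W)\,d\hat\mu(W'),
\]
where $\Gamma'\subset W'$ is the range of the holonomy from $W$. By Lemma \ref{lem-hol} and the Cauchy--Schwarz inequality,
\[
\mathcal D\le C_\delta\sum_k\theta^k\|\Delta_kf\|_{L^2(\M_i)}.
\]

For the lower bound, put $t_-=\sup\{t:\leb(u<t)\le\beta\}$ and $t_+=\inf\{t:\leb(u>t)\le\beta\}$. For $t\in(t_-,t_+)$, let $A=\{u>t\}$. Let $B$ be the union of the stable manifolds on which $A$ has conditional measure greater than $1/2$. By Lemma \ref{lem-hopf},
\[
\eta<\leb(A\triangle B)\le\int|1_A(x)-1_A(y)|\,d\nu\le\int_{G\times G}|1_A(x)-1_A(y)|\,d\nu+\frac\eta2 .
\]
Integrating in $t$ gives $t_+-t_-\le2\mathcal D/\eta$.

Since $u\in[t_-,t_+]$ outside a set of measure at most $2\beta$, we obtain
\[
\|u-\bar u\|_{L^1(\M_i)}\le C(t_+-t_-)+C\sqrt\beta\,\|u-\bar u\|_{L^2(\M_i)}.
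\]
It remains to choose $\beta$ with $C\sqrt\beta\le\eps$.
\qed

To pass from one cell to another we need some plane geometry. Call a pair $(i,j)$ \emph{wide} if $\mu(\M_i\cap T^{-1}\M_j)\ge c_0$. This relation is symmetric.

\begin{lemma}\label{lem-walk}
There are constants $c_0$ and $L$ such that, whenever $i\sim j$ or $i=j$, there is a walk from $i$ to $j$ made of exactly $L$ wide steps.
\end{lemma}

\proof The Voronoi region of $O_i$ is the closed set of points for which $O_i$ is a nearest scatterer. By (A3), these regions have bounded diameter.

Suppose that the regions of $O_i$ and $O_j$ meet. Then an open disc of radius at most $\tau_+$, free of scatterers, is tangent to both. The chord between the two tangency points has length at least $\tau_-$. It therefore makes an angle at least $c$ with both boundaries. Away from its endpoints it lies at depth at least $c$ in the disc, and near its endpoints there is no third scatterer. So all segments from $\partial O_i$ to $\partial O_j$ within a fixed distance of the chord are free flights. Hence $(i,j)$ is wide if $c_0$ is small.

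Following the regions that meet the segment $[z_i,z_j]$, we join adjacent scatterers by wide walks of bounded length. By Lebesgue's covering theorem, every large enough square contains a point common to three regions. So there is a wide triangle within bounded distance of every scatterer. Going around it corrects the parity of a walk, and going back and forth along an edge adjusts its length.
\qed

\subsection{The main estimate}

Call $h:\M\to\R$ \emph{admissible} if it is bounded, Borel, constant on stable manifolds and zero outside finitely many cells. The indicator of a cell is an example. For admissible $h$, set
\[
H(i)=\sup_{\M_i}|h|,\qquad f_n=h\circ T^n,\qquad u_n=E_0f_n,\qquad w_n=u_{n-1}\circ T-u_n .
\]
Each $f_n$ is admissible. Since $E_kf_n=u_{n-k}\circ T^k$ for $k\le n$, we have
\begin{equation}\label{incr}
E_0w_n=0,\qquad\Delta_kf_n=w_{n-k}\circ T^k\quad(0\le k<n).
\end{equation}

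\paragraph{Dissipation and oscillation:} Define $e_0=H$ and
\begin{align*}
e_n(i)&=\|w_n\|_{L^2(\M_i)}\qquad(n\ge1),\\
N_n(i)&=\sup_\ell|V|^{1/2}\,|\ell(f_n)-\bar u_n(i)|+|\nabla\bar u_n|(i)\qquad(n\ge0).
\end{align*}
The supremum is over all standard pairs in $\M_i$. By (B3),
\begin{equation}\label{L2N}
\|u_n-\bar u_n\|_{L^2(\M_i)}\le CN_n(i).
\end{equation}

\begin{proposition}\label{prop-main}
There is $\lambda\in(0,1)$ such that, for every admissible $h$ and all $i,n$,
\[
N_n(i)^2\le C\sum_{m=0}^n\sum_{j\in I}\lambda^{d(i,j)+n-m}\,e_m(j)^2 .
\]
\end{proposition}

\proof Fix $\lambda\in(\theta^{1/4},1)$ and a pair $(i,n)$. For $j\in I$ and $0\le m\le n$, put $\omega(j,m)=\lambda^{-(d(i,j)+n-m)}$, and let
\[
\sN=\sup_{j,m}\frac{N_m(j)}{\omega(j,m)},\qquad\se=\sup_{j,m}\frac{e_m(j)}{\omega(j,m)} .
\]
Both are finite, and it suffices to prove $\sN\le C\se$. We abbreviate $\omega=\omega(j,m)$. Moving back $k$ units of time and at most $k$ steps in the graph multiplies $\omega$ by at most $\lambda^{-2k}$. In particular,
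\begin{equation}\label{early}
\sup_{\M_j}|f_m|\le\lambda^{-2m}\se\,\omega,\qquad N_m(j)\le C\lambda^{-2m}\se\,\omega .
\end{equation}

We need two bounds on martingale increments. For all $k\ge0$ and all pairs $\ell$ in $\M_j$ with $|V|\ge\delta$,
\begin{align}
\|\Delta_kf_m\|_{L^2(\M_j)}&\le C(k+1)\lambda^{-2k}\,\se\,\omega,\label{D1}\\
\|\Delta_kf_m\|_{L^2(\ell)}&\le C_\delta\,\lambda^{-2k}(\sN+\se)\,\omega .\label{D2}
\end{align}
For $k\ge m$, both follow from (\ref{early}). For $k<m$, (\ref{D1}) follows from (\ref{incr}), because $T^k\M_j$ meets $O((k+1)^2)$ cells. For (\ref{D2}), note that $E_{k+1}f_m=\ell_{k+1}(f_{m-k-1})$. This differs from the $E_k$-measurable function $\bar u_{m-k-1}\circ T^k$ by at most $C|V_{k+1}|^{-1/2}\lambda^{-2k}\sN\omega$. Now apply (B2).

Call a quantity attached to $(j,m)$ \emph{negligible} if, for every $\eps>0$, it is at most $(\eps\sN+C_\eps\se)\,\omega$. The constant $C_\eps$ must not depend on $h,i,n,j,m$.

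\medskip\noindent
\emph{Step 1: $\|u_m-\bar u_m\|_{L^1(\M_j)}$ is negligible.} This follows from Lemma \ref{lem-poinc}, (\ref{L2N}) and (\ref{D1}).

\medskip\noindent
\emph{Step 2: $|\nabla\bar u_m|(j)$ is negligible.} On $\M_j\cap T^{-1}\M_{j'}$ we have
\[
\bar u_m(j)-\bar u_{m-1}(j')=(\bar u_m-u_m)-w_m+(u_{m-1}-\bar u_{m-1})\circ T .
\]
If $(j,j')$ is wide, we integrate over this set and use Step 1 to see that the left-hand side is negligible. Now let $j'\sim j$ be arbitrary and $m\ge L$. By Lemma \ref{lem-walk}, both $\bar u_m(j)$ and $\bar u_m(j')$ differ negligibly from $\bar u_{m-L}(j)$. For $m<L$, use (\ref{early}).

\medskip\noindent
\emph{Step 3: for fixed $\delta$, the difference $|\ell(f_m)-\bar u_m(j)|$ is negligible, uniformly over pairs in $\M_j$ with $|V|\ge\delta$.} For $0<t\le\eta$, let $\ell^t$ be the translate of $\ell$ by $t$ in the direction $r$. By (B3), the holonomy between $\ell$ and $\ell^t$ is defined outside a set of measure $C_\delta\eta$ on either curve. By (B4), $\phi'=1+O(\eta^{1/3})$ on its range. So Lemma \ref{lem-hol} applies with $\zeta\le C_\delta\eta^{1/3}$, and (\ref{D2}) gives
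\[
|\ell(f_m)-\ell^t(f_m)|\le C_\delta\sum_k\min\{\theta^k,\eta^{1/3}\}\lambda^{-2k}(\sN+\se)\,\omega\le\eps(\sN+\se)\,\omega,
\]
provided that $\eta=\eta(\delta,\eps)$ is small.

The average of $\ell^t$ over $t\in(0,\eta)$ is a probability measure $g\,d\mu$. Its density equals $\varrho(\ph)/(\eta\cos\ph)$ on a tube and vanishes elsewhere. Thus $g\le C_{\delta,\eta}$ and $\|g-E_kg\|_{L^2(\M_j)}\le C_{\delta,\eta}\Lambda^{-k/3}$. By (\ref{mart2}) and (\ref{D1}),
\[
|\mu(gf_m)-\bar u_m(j)|\le C_{\delta,\eta}\left(\|u_m-\bar u_m\|_{L^1(\M_j)}+\se\,\omega\right).
\]
This is negligible by Step 1.

\medskip\noindent
\emph{Step 4: conclusion.} Fix a large $k$ and put $\delta=\theta^k$. For any pair $\ell$ in $\M_j$, (B2) gives
\[
\ell\big(|V_k|^{-1/2}1_{|V_k|<\delta}\big)\le C\theta^{k/2}|V|^{-1/2}.
\]
Indeed, use Jensen's inequality if $|V|\le\delta$, and the bound $\delta^{1/2}\ell(1/|V_k|)$ otherwise.

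Let $m\ge k$ and write $\ell(f_m)=\ell(\ell_k(f_{m-k}))$. On the components with $|V_k|<\delta$, use the definition of $\sN$. On the others, use Step 3. To compare the cell reached at time $k$ with $\M_j$, use Step 2. We obtain
\[
|\ell(f_m)-\bar u_{m-k}(j)|\le C\theta^{k/2}\lambda^{-2k}|V|^{-1/2}\,\sN\,\omega+(\eps\sN+C_{k,\eps}\se)\,\omega ,
\]
where $C$ does not depend on $k$. Averaging over the unstable manifolds in $\M_j$ gives the same bound for $|\bar u_m(j)-\bar u_{m-k}(j)|$, without the factor $|V|^{-1/2}$. Together with Step 2, this yields
\[
N_m(j)\le\big[C(\theta^{k/2}\lambda^{-2k}+\eps)\,\sN+C_{k,\eps}\,\se\big]\,\omega .
\]
For $m<k$, the same inequality follows from (\ref{early}). Since $\lambda^2>\theta^{1/2}$, we can choose $k$ and $\eps$ so that $\sN\le\sN/2+C\se$.
\qed

\subsection{Proof of Theorem \ref{thm-gauss}}

We keep the notation of the previous subsection. For functions on $I$, the norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to the counting measure.

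Time reversal enters through the symmetry of $\mu_{ij}=\mu(\M_i\cap T^{-1}\M_j)$. For functions $a,b$ on $I$, it gives
\[
\mu\big((a-a\circ T^{-1})\,b\big)=\frac12\sum_{i,j}\mu_{ij}\,(a(i)-a(j))\,(b(i)-b(j)).
\]
Hence, for a function $v$ on $\M$,
\begin{equation}\label{flux}
\big|\mu\big((a-a\circ T^{-1})\,v\big)\big|\le C\sum_i|\nabla a|(i)\left(\|v-b\|_{L^1(\M_i)}+|\nabla b|(i)\right).
\end{equation}
In all our applications these sums are finite.

Let $\Theta\ge0$ be a function on $I$ and let $\sigma\in\R$. Assume that $\Theta$ has finite support or that $\sigma=0$. By (\ref{incr}) and the invariance of $\mu$,
\begin{equation}\label{ident}
\mu(\Theta(u_n-\sigma)^2)+\sum_I\Theta e_n^2=\mu\big((\Theta\circ T^{-1})(u_{n-1}-\sigma)^2\big).
\end{equation}
Apply (\ref{flux}) with $v=(u_{n-1}-\sigma)^2$ and $b=(\bar u_{n-1}-\sigma)^2$, and use (\ref{L2N}). We obtain the \emph{local energy inequality}
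\begin{equation}\label{energy}
\begin{split}
\mu(\Theta(u_n-\sigma)^2)+\sum_I\Theta e_n^2\le{}&\mu(\Theta(u_{n-1}-\sigma)^2)\\
&+C\sum_I|\nabla\Theta|\left(|\bar u_{n-1}-\sigma|\,N_{n-1}+N_{n-1}^2\right).
\end{split}
\end{equation}

\begin{lemma}\label{lem-nash}
If $\|H\|_1\le1$, then for all $n\ge0$,
\[
\|u_n\|_{L^2}\le\frac C{(n+1)^{1/2}},\qquad\|u_{n+1}-u_n\|_{L^2}\le\frac C{(n+1)^{3/2}},\qquad\|e_n\|_2+\|N_n\|_2\le\frac C{n+1}.
\]
\end{lemma}

\proof Put $U_n=\|u_n\|_{L^2}$. By (\ref{ident}) with $\Theta=1$ and $\sigma=0$, we have $U_{n-1}^2-U_n^2=\|e_n\|_2^2$. So $U_n$ decreases, and Proposition \ref{prop-main} gives $\|N_m\|_2\le C$ and
\begin{equation}\label{tail}
\sum_{m\ge2n}\|N_m\|_2^2\le C(U_n^2+\lambda^n).
\end{equation}
We also have $\|\bar u_m\|_1\le C$. Nash's inequality $\|a\|_2^2\le C\|a\|_1\|\nabla a\|_2$ and (\ref{L2N}) therefore give $U_m^2\le C\|N_m\|_2$. Choosing the best $m\in[2n,4n]$, we find
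\[
U_{4n}^2\le Cn^{-1/2}(U_n+\lambda^{n/2}).
\]
The numbers $b_k=2^kU_{4^k}$ thus satisfy $b_{k+1}^2\le C(b_k+1)$, so they are bounded. This proves the first estimate.

The sequence $v_n=u_{n+1}-u_n$ is generated by the admissible function $h\circ T-h$. So $\|v_n\|_{L^2}$ decreases, and its oscillations $N_n'\le N_n+N_{n+1}$ satisfy (\ref{tail}) with $\|v_n\|_{L^2}$ in place of $U_n$. By (\ref{flux}) and (\ref{L2N}),
\begin{align*}
\|v_m\|_{L^2}^2&=\mu\big((\bar v_m\circ T^{-1}-\bar v_m)\,u_m\big)+\|v_m-\bar v_m\|_{L^2}^2\\
&\le C\|N'_m\|_2\left(\|N_m\|_2+\|N_{m+1}\|_2\right).
\end{align*}
Sum over $m\in[2n,4n]$ and use (\ref{tail}) for both sequences. This gives
\[
n\,\|v_{4n}\|_{L^2}^2\le Cn^{-1/2}\big(\|v_n\|_{L^2}+\lambda^{n/2}\big),
\]
and the same iteration shows that $n^{3/2}\|v_n\|_{L^2}$ is bounded.

Finally, $\|e_n\|_2^2\le2U_{n-1}\|v_{n-1}\|_{L^2}\le Cn^{-2}$. The bound on $N_n$ follows from Proposition \ref{prop-main}.
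\qed

The next lemma turns these global bounds into pointwise ones.

\begin{lemma}\label{lem-holder}
There is $\beta\in(0,1/2]$ such that, if $\|H\|_1\le1$ and $n\ge1$, then $|\bar u_n|\le C/n$ and
\[
e_n(i)+N_n(i)\le Cn^{-1-\beta/2},\qquad|\bar u_n(i)-\bar u_n(j)|\le Cn^{-1-\beta/2}\,|z_i-z_j|^\beta .
\]
\end{lemma}

\proof Fix $z\in\R^2$ and let $B_R=\{i:|z_i-z|\le R\}$. Let $R\ge R_0$, where $R_0$ is a large constant. Take a cutoff $\Theta$ with values in $[0,1]$, equal to 1 on $B_{2R}$ and to 0 outside $B_{3R}$, with $|\nabla\Theta|\le C/R$. For $m\ge1$, Poincar\'e's inequality on an annulus and on a disc provides a mean value $\sigma$ such that
\begin{align*}
\sum_{\nabla\Theta\ne0}|\bar u_{m-1}-\sigma|^2&\le CR^2\sum_{B_{4R}\setminus B_R}N_{m-1}^2,\\
\mu(\Theta(u_{m-1}-\sigma)^2)&\le CR^2\|N_{m-1}\|_2^2 .
\end{align*}
We also have $(u_{m-1}-\sigma)^2-(u_m-\sigma)^2\le2|u_{m-1}-\sigma|\,|u_m-u_{m-1}|$. So (\ref{energy}) and Lemma \ref{lem-nash} give
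\begin{equation}\label{cacc}
\sum_{B_R}e_m^2\le C\sum_{B_{4R}\setminus B_R}N_{m-1}^2+CR\,m^{-5/2}.
\end{equation}

To handle the memory in Proposition \ref{prop-main}, define
\[
\hat e^2=\sum_{m=0}^n\lambda^{(n-m)/2}e_m^2,\qquad\hat N^2=\sum_{m=0}^n\lambda^{(n-m)/2}N_m^2,\qquad\mathcal E(R)=\sum_{B_R}\hat e^2 .
\]
Then $\mathcal E(R)\le Cn^{-2}$ and
\begin{equation}\label{hat}
\hat N(i)^2\le C\sum_j\lambda^{d(i,j)}\hat e(j)^2 .
\end{equation}
Let $M=\sup_{R\ge R_0/2}R^{-2\beta}\mathcal E(R)$, which is finite. Sum (\ref{cacc}) with the weights $\lambda^{(n-m)/2}$. The missing term $m=0$ is exponentially small in $n$. In (\ref{hat}), the indices $j\notin B_{5R}\setminus B_{R/2}$ contribute at most $Ce^{-cR}MR^{2\beta}$ in total, as one sees by summing over dyadic annuli. Therefore
\[
\mathcal E(R/2)\le C_1\big[\mathcal E(5R)-\mathcal E(R/2)\big]+Ce^{-cR}MR^{2\beta}+CR\,n^{-5/2},
\]
with constants independent of $\beta\le1/2$ and of $R_0$.

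Add $C_1\mathcal E(R/2)$ to both sides and put $\vartheta=C_1/(C_1+1)<1$. For $R\le\sqrt n$ we have $Rn^{-5/2}\le n^{-2-\beta}R^{2\beta}$. For $R>\sqrt n$ we have directly $\mathcal E(R/2)\le Cn^{-2-\beta}R^{2\beta}$. Hence
\[
M\le\big(10^{2\beta}\vartheta+Ce^{-cR_0}\big)M+Cn^{-2-\beta}.
\]
For $\beta$ small and $R_0$ large, this gives $M\le Cn^{-2-\beta}$. By (\ref{hat}), for all $z$ and all $R\ge1$,
\[
\sum_{B_R}(e_n^2+N_n^2)\le Cn^{-2-\beta}R^{2\beta}.
\]
Taking $R=1$ bounds $e_n$ and $N_n$. Since $|\nabla\bar u_n|\le N_n$, the H\"older estimate follows from Morrey's Dirichlet growth theorem \cite[Thm.~7.19]{gt}. Averaging it over a disc of radius $C\sqrt n$ and using $\|\bar u_n\|_1\le C$ gives $|\bar u_n|\le C/n$.
\qed

\begin{lemma}\label{lem-davies}
Let $A,B\subset I$ be finite, let $h$ be the indicator of $\bigcup_{j\in B}\M_j$, and let $n\ge1$. Then
\[
\sum_{i\in A}\bar u_n(i)\le C\sqrt{\#A\,\#B}\;e^{-c\,d(A,B)^2/n},\qquad N_n(i)\le C\sqrt{\#B}\;e^{-c\,d(i,B)^2/n}.
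\]
\end{lemma}

\proof For small $\alpha>0$, take $\Theta(i)=e^{2\alpha d(i,B)}$, so that $|\nabla\Theta|\le C\alpha\Theta$. Put $y_m=\mu(\Theta u_m^2)$ and $s_n=\sum_{m=0}^n\sum_I\Theta e_m^2$. By Proposition \ref{prop-main},
\[
\sum_{m=0}^n\sum_I\Theta N_m^2\le Cs_n.
\]
Sum (\ref{energy}) over time, with $\sigma=0$, and use $\alpha|\bar u|N\le\eps N^2+\alpha^2\bar u^2/\eps$. This gives
\[
y_n+s_n\le C\,\#B+C(\eps+\alpha)s_n+C\eps^{-1}\alpha^2\sum_{m<n}y_m .
\]
If $\eps$ and $\alpha$ are small, the middle term can be absorbed. Gronwall's lemma then gives $y_n+s_n\le Ce^{C\alpha^2n}\,\#B$.

Both claims follow, with the factor $e^{-\alpha d+C\alpha^2n}$ in place of the Gaussian, where $d$ is the relevant distance. If $d\le n+1$, choose $\alpha=cd/n$. If $d>n+1$, the left-hand sides vanish.
\qed

We can now prove the theorem, with $\gamma=\beta/4$. For $h=1_{\M_j}$ we have $\bar u_n(i)=\mu_jp_n(i,j)$.

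\paragraph{Part (b):} Lemma \ref{lem-holder} and the symmetry of $p_n$ give $p_n\le C/n$ and the H\"older estimate in both space variables, with exponent $\beta$.

Let $n<m\le2n$. By Lemma \ref{lem-nash}, $\|\bar u_m-\bar u_n\|_2\le C(m-n)n^{-3/2}$. Average $\bar u_m-\bar u_n$ over the disc of radius $R=C\sqrt{m-n}$ around $z_i$. We get
\[
|\bar u_m(i)-\bar u_n(i)|\le Cn^{-1-\beta/2}R^\beta+CR^{-1}(m-n)n^{-3/2}\le\frac Cn\Big(\frac{m-n}n\Big)^{\beta/2}.
\]
Because $p_n\le C/n$, the case $m>2n$ is trivial and the exponent $\beta$ may be lowered to $\gamma$.

\paragraph{Upper bound in (a):} Write $p_n(i,j)=\eps/n$, with $0<\eps\le C$. Let $A$ and $B$ be the sets of scatterers whose centroids lie within $c\,\eps^{1/\gamma}\sqrt n$ of $z_i$ and $z_j$ respectively. By (b), $p_n\ge\eps/(2n)$ on $A\times B$. Moreover $\#A,\#B\ge c\,\eps^{2/\gamma}n$, and $d(A,B)\ge c|z_i-z_j|-C\sqrt n$. Lemma \ref{lem-davies} gives
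\[
\eps^{1+2/\gamma}\le Ce^{-c|z_i-z_j|^2/n},
\]
which is the upper bound.

\paragraph{Approximate Markov property:} Take a suitable weighted geometric mean of the bounds on $N_n$ in Lemmas \ref{lem-holder} and \ref{lem-davies}. For every standard pair $\ell$ in $\M_i$, this gives
\begin{equation}\label{pair}
|\ell(T^{-n}\M_j)-\mu_jp_n(i,j)|\le C|V|^{-1/2}\,n^{-1-\gamma}\,e^{-c|z_i-z_j|^2/n}.
\end{equation}
By (B2) and (B3), $\int_{\M_i}|W^u(T^nx)|^{-1/2}d\mu\le C$ for all $n$. So, conditioning on the unstable manifold at time $n$, we obtain
\begin{equation}\label{ck}
p_{n+m}(i,j)=\sum_k\mu_k\,p_n(i,k)\,p_m(k,j)+O(m^{-1-\gamma}).
\end{equation}

\paragraph{Lower bound in (a):} By the upper bound, at least half of the probability $\mu_kp_n(i,k)$ lies within $C\sqrt n$ of $z_i$. The Cauchy--Schwarz inequality gives $\sum_k\mu_kp_n(i,k)^2\ge c/n$. By (\ref{ck}) and symmetry, $p_{2n}(i,i)\ge c/n$ for $n\ge C$.

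By (b) and (\ref{pair}), there are then constants $\eps_0,c_1>0$ with the following property. For every $\delta>0$, every $s\ge s_0(\delta)$ and every pair $\ell$ in $\M_i$ with $|V|\ge\delta$,
\begin{equation}\label{near}
\ell(T^{-s}\M_j)\ge c_1/s\qquad\text{whenever }|z_i-z_j|\le\eps_0\sqrt s .
\end{equation}

Now let $K=1+\lfloor C_2|z_i-z_j|^2/n\rfloor$, where $C_2$ is large. Split $n$ into $K$ integers between $s=\lfloor n/K\rfloor$ and $s+1$. Consider discs $D_0,\dots,D_K$ of radius $\eps_0\sqrt s/4$, with centers equally spaced from $z_i$ to $z_j$. By the choice of $C_2$, any two points of consecutive discs are within $\eps_0\sqrt s$ of each other.

By (\ref{near}), a pair of length at least $\delta$ located in $D_{k-1}$ arrives in $D_k$, after the $k$th block of time, with probability at least $c_2>0$. The constant $c_2$ does not depend on $\delta$. By (B2), the pair ends on a component shorter than $\delta$ with probability at most $C(\delta+\theta^s)$. Fix $\delta$ small and require $s$ to be large, so that this is at most $c_2/2$. The requirement on $s$ holds when $n\ge C$ and $|z_i-z_j|\le cn$.

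For small $\delta$, half of $\M_i$ lies on unstable manifolds of length at least $\delta$. We iterate the previous estimate $K-1$ times and use (\ref{near}) for the last block. This gives $p_n(i,j)\ge c\,(c_2/2)^{K-1}/n$, as required.

\paragraph{Part (c):} Assume $\|g\|\le1$, and suppose first that $h$ is admissible. We have $|g-E_kg|\le C\Lambda^{-k}$. By (\ref{mart2}), (\ref{incr}), (\ref{L2N}) and Lemma \ref{lem-holder},
\begin{equation}\label{half}
|\mu((h\circ T^n)g)-\mu(g)\,\bar u_n(i)|\le Cn^{-1-\beta/2}\,\|H\|_1 .
\end{equation}

Now let $h$ be Lipschitz and supported on $\M_j$, with $\|h\|\le1$. We may assume that $n$ is large. Put $m=\lceil2\log n/\log\Lambda\rceil$, and let $h^*(x)$ be the value of $h\circ T^m$ at the midpoint of $W^s(x)$. Then $h^*$ is admissible, is supported on $O(m^2)$ cells, and satisfies $|h^*-h\circ T^m|\le Cn^{-2}$. Applying (\ref{half}) to $h^*$ at time $n-m$ gives
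\[
\mu((h\circ T^n)g)=\frac{\mu(g)}{\mu_i}\,\mu((h\circ T^n)1_{\M_i})+O(n^{-1-\gamma}).
\]
By time reversal, the last integral equals $\mu((1_{\M_i}\circ T^n)(h\circ\mathcal I))$. By (\ref{half}) again, this is $\mu(h)\,\mu_i\,p_n(j,i)+O(n^{-1-\gamma})$. This ends the proof of Theorem \ref{thm-gauss}.
\qed

\subsection{Proof of Theorem \ref{thm-limit}}

The centroids are uniformly separated and uniformly dense, and $\mu_i\asymp1$. So (a) holds along a subsequence, with $c\le\rho\le C$.

By Theorem \ref{thm-gauss}(a),(b) and the Arzel\`a--Ascoli argument, the rescaled kernels converge along a further subsequence, in the sense of (b), to a continuous function $q$. It is symmetric in the space variables and satisfies
\begin{equation}\label{qbounds}
\frac ct\,e^{-C|z-z'|^2/t}\le q(t,z,z')\le\frac Ct\,e^{-c|z-z'|^2/t}.
\end{equation}
The Gaussian upper bound allows us to pass to the limit in $\sum_j\mu_jp_n(i,j)=1$ and in (\ref{ck}). Hence $q$ is the kernel of a symmetric Markov semigroup on $L^2(\rho\,dz)$, which is strongly continuous by (\ref{qbounds}). All the estimates used here are uniform over gases with the same $\kappa_\pm,\tau_\pm$.

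We now identify the generator. The Dirichlet form of the semigroup is
\[
\mathcal Q(f)=\lim_{t\to0}\frac1{2t}\iint(f(z)-f(z'))^2\,q(t,z,z')\,\rho(z)\rho(z')\,dz\,dz',
\]
and its domain is the set of $f\in L^2$ for which the limit is finite. By (\ref{qbounds}), this domain is $H^1(\R^2)$ and $\mathcal Q(f)\asymp\int|\nabla f|^2$. Also by (\ref{qbounds}), the symmetric matrices
\[
\mathbf A_t(z)=\frac{\rho(z)}{2t}\int(z'-z)\otimes(z'-z)\,q(t,z,z')\,\rho(z')\,dz'
\]
satisfy $c\le\mathbf A_t\le C$. Let $\mathbf A$ be a weak-$*$ limit point of $\mathbf A_t$ as $t\to0$. For $f\in C_c^\infty$, Taylor's formula shows that the expression under the limit equals $\int\nabla f\cdot\mathbf A_t\nabla f+O(\sqrt t)$. Thus
\[
\mathcal Q(f)=\int\nabla f\cdot\mathbf A\nabla f\,dz
\]
on $C_c^\infty$, and by density on $H^1$. So the generator is $\mathcal L$, and (b) is proved.

For (c), it suffices to treat a set of initial densities that is dense in $L^1$. We take those that are bounded, have bounded support and are constant on the elements of some level. After finitely many steps, such a distribution is a mixture of the pairs $\mu_W$. By (B2) and (B3), the mean of $|W|^{-1/2}$ stays bounded at all later times.

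Summing (\ref{pair}) over $j$ gives
\[
\sum_j|\ell(T^{-n}\M_j)-\mu_jp_n(i,j)|\le C|V|^{-1/2}n^{-\gamma}.
\]
Fix $0<t_1<\dots<t_l$ and condition successively on the unstable manifolds at the times $\lfloor t_1R_k^2\rfloor,\dots,\lfloor t_lR_k^2\rfloor$. The joint law of the scatterers hit at these times is then within $o(1)$, in total variation, of the Markov law built from the kernels $p_n$. By (a), (b) and the Gaussian upper bound, the finite-dimensional distributions converge to those of the diffusion.

Finally, (\ref{pair}) and Theorem \ref{thm-gauss}(a) show that the mean of $|Z\circ T^{m+n}-Z\circ T^m|^4$ is $O(n^2)$, uniformly in $m$. Tightness follows from Kolmogorov's criterion.
\qed

\end{document}
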